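\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,parskip,natbib,hyperref}

\newcommand{\Bbf}{\mathbf{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\inj}{\mathrm{inj}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{assum}{Assumption}

\title{A Uniform Khintchine Inequality for the Operator Norm\\ of Dependent Random Matrices and Its Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X(\beta)$ be an $N\times T$ sub-Gaussian matrix indexed by an arbitrary set $\Bbf$, with arbitrary dependence among its entries. We show that, up to logarithmic factors, $\E\sup_\beta\|X(\beta)\|$ is at most $\gamma+\sigma+\rho$. Here $\gamma$ is the largest Talagrand functional of a \emph{scalar} process $u'X(\cdot)v$, while the matrix variance $\sigma$ and the weak variance $\rho$ are computed from a model for the marginal covariances. For Gaussian processes and an exact model, $\gamma+\sigma$ is also a lower bound, and $\rho$ cannot be omitted. The method gives a noncommutative Khintchine inequality for tensors of every order. The expected injective norm of a Gaussian tensor of order $r$ and dimension $d$ is at most $Cr^3(\log d)^{7/2}s$, where $s^2$ is the largest operator norm of a partial trace of its covariance over one index. We also apply the bound to two estimators for panel data.
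\end{abstract}

\section{Introduction}

The norm of a single Gaussian matrix is well understood. For independent entries, a line of work that includes \citet{Geman}, \citet{Lat05} and \citet{BvH} led to the two-sided estimate of \citet{LvHY}. For arbitrarily dependent entries, the noncommutative Khintchine inequality \citep{LP,Buch} determines $\E\|X\|$ up to a factor $\sqrt{\log(N+T)}$ from $\E XX'$ and $\E X'X$. \citet{BBvH} show that a weak variance parameter controls when this factor can be removed.

Much less is known when the matrix depends on a parameter and the bound has to hold for all of its values at once. \citet{FM} proved that $\E\sup_\beta\|X(\beta)\|$ is at most of order $\sqrt{\max(N,T)}+\gamma_2(\Bbf,d_\Bbf)$ when each row is a moving average of innovations that are independent across rows and columns. Their chaining argument uses one metric $d_\Bbf$ for all directions $(u,v)$. Under general dependence each direction has its own metric, and the largest of these can overstate the answer by a power of the dimension. For \emph{stationary} vector-valued Gaussian processes, a theorem of Fernique shows that it is enough to examine one marginal and the scalar processes separately; see \citet[Chapter 13]{LT} and \citet{Tal96}. Without stationarity that statement is false, as we show in Section \ref{sec:ex}.

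The difficulty is already present when $X(\beta)$ is multilinear in vectors from Euclidean balls. The uniform norm is then the injective norm of a random tensor. For general covariances, the available bounds are those of \citet{Lat06}, \citet{BGJLR} and \citet{AA}. They involve variances summed over two or more indices and can lose a power of the dimension, which Bandeira et al.\ attribute to a volumetric barrier. \citet{Boe} and \citet{DW} remove this loss for independent entries. Finding a tensor counterpart of the noncommutative Khintchine inequality is the problem behind Conjecture 16 in \citet{Open}.

This paper gives a uniform bound with no restriction on the parameter set, on stationarity, or on the dependence among the entries. Theorem \ref{thm:main} states that
\[
\E\sup_{\beta\in\Bbf}\|X(\beta)\|\le CK\Big(\log(N+T)\,\gamma+\log^3(N+T)\sqrt{\log(2nNT)}\,(\sigma+\rho)\Big).
\]
The term $\gamma$ involves scalar processes only. The terms $\sigma$ and $\rho$, and the integer $n$, describe the marginal covariances and ignore the dependence across $\beta$. For Gaussian processes the bound is sharp up to logarithms whenever this description is exact and $\rho\le C\sigma$. Theorem \ref{thm:tensor} and Corollary \ref{cor:tensor} give the inequality for tensors. To our knowledge, it is the first bound for arbitrary covariance and arbitrary order that loses only logarithms against a variance summed over a single index. We do not settle Conjecture 16 itself, and we have not optimized the powers of the logarithms.

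The main step is a bilinear version of the dual Sudakov inequality of \citet{PT}. Suppose that a bilinear map into matrices has small matrix variance in each argument separately. Then a small set of linear functionals nearly computes the norm of every matrix in its range. To prove this, we write a high power of the matrix as a bilinear form of fixed operators on symmetric tensor powers. The operators are built so that they register noise in one argument and their transposes register noise in the other. Linearizing a polynomial on a tensor power is an idea from \citet{KdW} and from the Kikuchi matrices of \citet{WAM}. Long products of such matrices were used by \citet{KM} in coding theory.

Section \ref{sec:bound} proves the uniform bound, and Section \ref{sec:app} applies it to tensors and to estimation. Section \ref{sec:ex} shows that $\rho$ and $n$ must appear. Section \ref{sec:concl} concludes. Two lemmas are proved in the appendix.

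The letters $C$ and $c$ stand for positive absolute constants whose values may change. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the Schatten norm, $\|\cdot\|_F$ for the Frobenius norm, and $\langle W,M\rangle=\tr W'M$. The \emph{nuclear ball} $\{\|W\|_1\le1\}$ is the convex hull of the matrices $uv'$ with $|u|=|v|=1$. An expected supremum over $\Bbf$ means the supremum of the expected maxima over finite subsets. This is the usual quantity for separable processes.

\section{Uniform bound on the operator norm}\label{sec:bound}

\subsection{Chaining with norming sets}

We first record the classical facts that we use. Facts (F1) and (F2) can be found in \citet[Chapters 5, 7 and 8]{Ver}, and (F3) is Theorem 4.1.1 of \citet{Tropp}. Throughout, $g=(g_1,g_2,\dots)$ has independent standard normal coordinates. Talagrand's functional is
\[
\gamma_2(\Bbf,d)=\inf\sup_{\beta\in\Bbf}\sum_{k\ge0}2^{k/2}d(\beta,\Bbf_k),
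\]
where the infimum is over subsets with $|\Bbf_0|=1$ and $|\Bbf_k|\le2^{2^k}$.

\begin{itemize}
\item[(F1)] If a centered process satisfies $\|\xi_\beta-\xi_{\tilde\beta}\|_{\psi_2}\le Kd(\beta,\tilde\beta)$, then $\E\sup\xi_\beta\le CK\gamma_2(\Bbf,d)$. If it is Gaussian and $d$ is its $L_2$ metric, then also $\E\sup\xi_\beta\ge c\gamma_2(\Bbf,d)$.
\item[(F2)] For a bounded set $\cK$ in a Euclidean space, let $h_\cK(\theta)=\sup_{x\in\cK}\theta'x$. If $\cK$ is $\delta$-separated, then $\E h_\cK(g)\ge c\delta\sqrt{\log|\cK|}$. Replacing $\cK$ by a $1$-Lipschitz image does not increase $\E h_\cK(g)$. If $\cK_1,\dots,\cK_p$ lie in the centered ball of radius $\varepsilon$, then
\[
\E\max_ih_{\cK_i}(g)\le\max_i\E h_{\cK_i}(g)+\varepsilon\sqrt{2\log p}.
\]
\item[(F3)] For $N\times T$ matrices $A_s$, put
\[
\nu\big((A_s)_s\big)=\max\Big(\Big\|\sum_sA_sA_s'\Big\|,\Big\|\sum_sA_s'A_s\Big\|\Big)^{1/2}.
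\]
Then $\E\|\sum_sg_sA_s\|\le\sqrt{2\log(N+T)}\,\nu((A_s)_s)$.
\end{itemize}

Our first lemma bounds the Gaussian supremum over a union of sets. It does not require the sets to be close to one another. It requires only that, at each scale, a few of them nearly generate the convex hull of the union.

\begin{lem}\label{lem:chain}
Let $(\cK_W)_{W\in\cW}$ be nonempty compact subsets of the centered ball of radius $\kappa$ in a Euclidean space. Write $h_W=h_{\cK_W}$ and $h=\sup_Wh_W$, and suppose that $\E h_W(g)\le w$ for all $W$. Let $J\ge1$ and $\varepsilon_j=2^{-j}\kappa$. Suppose that finite sets $\cW_1,\dots,\cW_{J+1}\subset\cW$ satisfy, for all unit vectors $\theta$,
\begin{equation}\label{eq:norming}
h(\theta)\le\Big(1+\frac1J\Big)\max_{W\in\cW_j}h_W(\theta)+\varepsilon_j\quad(j\le J),
\qquad h(\theta)\le2\max_{W\in\cW_{J+1}}h_W(\theta).
\end{equation}
Then
\[
\E h(g)\le2e\sum_{j=1}^{J+1}\Big(w+\varepsilon_{j-1}\sqrt{2\log|\cW_j|}\Big).
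\]
\end{lem}

\begin{proof}
Put $c_j=1+1/J$ for $j\le J$ and $c_{J+1}=2$. We construct compact convex sets $\mathcal A_j$ such that $h\le h_{\mathcal A_j}+\varepsilon_j$ on the unit sphere for $j\le J$, starting from $\mathcal A_0=\{0\}$. By separation, this inequality says that every point of $\bigcup_W\cK_W$ is within $\varepsilon_j$ of $\mathcal A_j$.

Given $\mathcal A_{j-1}$, let $\pi$ be the nearest-point projection onto it, and set
\[
\mathcal D_j=\bigcup_{W\in\cW_j}\{x-\pi(x):x\in\cK_W\},\qquad
\mathcal A_j=c_j(\mathcal A_{j-1}+\conv\mathcal D_j).
\]
For $W\in\cW_j$ we have $c_jh_W\le h_{\mathcal A_j}$. Hence \eqref{eq:norming} continues the induction, and at the last step it gives $h\le h_{\mathcal A_{J+1}}$.

The map $x\mapsto x-\pi(x)$ is $1$-Lipschitz, and $\mathcal D_j$ lies in the ball of radius $\varepsilon_{j-1}$. Therefore (F2) yields
\[
\E h_{\mathcal A_j}(g)\le c_j\Big(\E h_{\mathcal A_{j-1}}(g)+w+\varepsilon_{j-1}\sqrt{2\log|\cW_j|}\Big).
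\]
Iterate this inequality and use $\prod_jc_j\le2e$.
\end{proof}

\subsection{Norming sets for bilinear families of matrices}

To use Lemma \ref{lem:chain}, we need sets $\cW_j$ with $\log|\cW_j|$ of order $\varepsilon_j^{-2}$. We obtain them from two lemmas. The first is a covering estimate for bilinear forms of operators. The operators need to be small only on the vectors at which they are evaluated.

\begin{lem}\label{lem:cover}
Let $(Y_\alpha)$ be a finite family of $p_1\times p_2$ matrices and let $a>0$. Let $\cS$ be any set of vectors of the form $(\tilde\psi'Y_\alpha\psi)_\alpha$, where $\psi$ and $\tilde\psi$ are unit vectors with
\[
\sum_\alpha|Y_\alpha\psi|^2\le a^2,\qquad\sum_\alpha|Y_\alpha'\tilde\psi|^2\le a^2.
\]
Then, for every $\delta>0$, the set $\cS$ contains a $\delta$-net of cardinality at most $\exp\big(C(a/\delta)^4\log(p_1+p_2)\big)$.
\end{lem}
\begin{proof}
See Appendix \ref{app:cover}.
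\end{proof}

The second lemma puts a matrix power into this form. Each of its two bounds involves the variance in one argument only.

\begin{lem}\label{lem:lift}
Let $Q(\cdot,\cdot)$ be a bilinear map from $\R^{n_1}\times\R^{n_2}$ to the symmetric $D\times D$ matrices, and let $m,P\ge2$ be integers. There are matrices $Y_{ij}$, $1\le i,j\le D$, of a common size with at most $(n_1n_2)^{mP}$ rows and columns, that have the following property. For all unit vectors $x,y$ there are unit vectors $\psi,\tilde\psi$ such that, with $Q=Q(x,y)$,
\begin{align}
\tilde\psi'Y_{ij}\psi&=(Q^P)_{ij},\label{eq:lift0}\\
\sum_{i,j}|Y_{ij}\psi|^2&\le\Big(\|Q^2\|_P+\frac1m\Big\|\sum_kQ(x,e_k)^2\Big\|_P\Big)^P,\label{eq:lift1}\\
\sum_{i,j}|Y_{ij}'\tilde\psi|^2&\le\Big(\|Q^2\|_P+\frac1m\Big\|\sum_sQ(e_s,y)^2\Big\|_P\Big)^P.\label{eq:lift2}
\end{align}
\end{lem}
\begin{proof}
See Appendix \ref{app:lift}.
\end{proof}

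\begin{prop}[Bilinear norming sets]\label{prop:norming}
Let $A:\R^S\times\R^n\to\R^{N\times T}$ be bilinear and let $\cB$ be a nonempty subset of the unit ball of $\R^n$. Suppose that
\begin{equation}\label{eq:twovar}
\nu\big((A(e_s,b))_s\big)\le\kappa\ \text{ for }b\in\cB,\qquad
\nu\big((A(\phi,e_k))_k\big)\le\kappa\ \text{ for }|\phi|\le1.
\end{equation}
For every $0<\varepsilon\le\kappa$ and $0<\eta\le1$, there is a subset $\cW$ of the nuclear ball with
\[
\log|\cW|\le C\,\frac{\kappa^2}{\eta^2\varepsilon^2}\,\log^2(N+T)\log(2Sn)
\]
such that, for all $|\phi|\le1$ and $b\in\cB$,
\[
\|A(\phi,b)\|\le(1+\eta)\max_{W\in\cW}\langle W,A(\phi,b)\rangle+\varepsilon.
\]
\end{prop}

\begin{proof}
By scaling, assume $\kappa=1$. Put
\[
D=N+T,\qquad P=\lceil4\varepsilon^{-1}\log D\rceil,\qquad m=7P,\qquad\delta=\sqrt{\eta/8},
\]
and let
\[
H(\phi,b)=\begin{pmatrix}0&A(\phi,b)\\A(\phi,b)'&0\end{pmatrix}.
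\]
The largest and smallest eigenvalues of $H(\phi,b)$ are $\pm\|A(\phi,b)\|$. By \eqref{eq:twovar} and the Cauchy--Schwarz inequality, $\|A(\phi,b)\|\le1$. Thus $Q=I+H(\phi,b)$ is positive semidefinite and $1\le\|Q\|\le2$.

\emph{Step 1: the normalized powers of $Q$ have a small net.} Associate with $(\phi,b)$ the unit vectors
\[
x=2^{-1/2}\big(1,\phi,\sqrt{1-|\phi|^2}\big)\in\R^{S+2},\qquad
y=2^{-1/2}\big(1,b,\sqrt{1-|b|^2}\big)\in\R^{n+2},
\]
whose coordinates are numbered from $0$. Then $Q=Q(x,y)$ for the bilinear map
\[
Q(x,y)=2x_0y_0I+2H\big((x_1,\dots,x_S),(y_1,\dots,y_n)\big).
\]
By \eqref{eq:twovar},
\[
\sum_{k=0}^{n+1}Q(x,e_k)^2=2I+2\sum_{k=1}^nH(\phi,e_k)^2\preceq4I,
\]
and in the same way $\sum_sQ(e_s,y)^2\preceq4I$. The Schatten $P$-norms of these sums are at most $4D^{1/P}\le7$. Since $\|Q^2\|_P\ge1$, the right-hand sides of \eqref{eq:lift1} and \eqref{eq:lift2} are at most
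\[
\|Q^2\|_P^P\,(1+1/P)^P\le e\|Q^P\|_F^2.
\]

We have $1\le\|Q^P\|_F\le2^P\sqrt D$. Divide the pairs $(\phi,b)$ into at most $3P$ classes according to the integer $l$ for which $2^l\le\|Q^P\|_F<2^{l+1}$. Within a class, Lemma \ref{lem:cover} applies to the matrices $2^{-l}Q^P$, viewed as vectors, with $Y_\alpha=2^{-l}Y_{ij}$ and $a^2=4e$. These vectors have length at least one, and normalization is $1$-Lipschitz on such vectors. It follows that the set of all matrices $E=Q^P/\|Q^P\|_F$ contains a $\delta$-net $\mathcal E$ in the Frobenius norm with
\[
\log|\mathcal E|\le\log(3P)+C\delta^{-4}mP\log(2Sn)\le C\eta^{-2}\varepsilon^{-2}\log^2D\,\log(2Sn).
\]

\emph{Step 2: the net gives norming functionals.} For $\tilde E\in\mathcal E$, let $W$ be twice the upper right $N\times T$ block of $\tilde E^2$, and let $\cW$ be the set of these matrices. For any $N\times T$ matrix $M$,
\[
\langle W,M\rangle=\tr\left[\tilde E^2\begin{pmatrix}0&M\\M'&0\end{pmatrix}\right]\le\|M\|,
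\]
because $\tilde E^2$ is positive semidefinite with trace one. So $W$ lies in the nuclear ball.

Fix $(\phi,b)$, and put $\lambda=\|A(\phi,b)\|$ and $F=\lambda I-H(\phi,b)=\|Q\|I-Q$. Then $0\preceq F\preceq2\lambda I$. H\"older's inequality gives $\tr Q^{2P+1}/\tr Q^{2P}\ge D^{-1/(2P+1)}\|Q\|$, so
\[
\|F^{1/2}E\|_F^2=\|Q\|-\frac{\tr Q^{2P+1}}{\tr Q^{2P}}\le\frac{2\log D}{2P+1}\le\frac\varepsilon4.
\]
Choose $\tilde E\in\mathcal E$ within $\delta$ of $E$, and let $W$ correspond to $\tilde E$. Then
\[
\lambda-\langle W,A(\phi,b)\rangle=\|F^{1/2}\tilde E\|_F^2\le\frac\varepsilon2+4\lambda\delta^2=\frac\varepsilon2+\frac{\eta\lambda}2.
\]
The claim follows because $(1+\eta)(1-\eta/2)\ge1$ and $1+\eta\le2$.
\end{proof}

\subsection{The main result}

Let $X(\beta)$, $\beta\in\Bbf$, be centered random $N\times T$ matrices. The set $\Bbf$ is arbitrary. We work with two assumptions.

\begin{assum}\label{as:sg}
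There are a constant $K$ and a centered Gaussian process $G(\beta)$ of $N\times T$ matrices such that, for all $\beta,\tilde\beta\in\Bbf$ and all unit vectors $u,\tilde u,v,\tilde v$,
\[
\|u'X(\beta)v-\tilde u'X(\tilde\beta)\tilde v\|_{\psi_2}\le K\|u'G(\beta)v-\tilde u'G(\tilde\beta)\tilde v\|_{L_2}.
\]
\end{assum}

\begin{assum}\label{as:env}
There are centered, jointly Gaussian $N\times T$ matrices $Z_1,\dots,Z_n$ and a map $b$ from $\Bbf$ to the unit ball of $\R^n$ such that $Z(\beta)=\sum_kb_k(\beta)Z_k$ satisfies
\[
\Var\langle W,G(\beta)\rangle\le\Var\langle W,Z(\beta)\rangle\qquad\text{for all }\beta\in\Bbf,\ W\in\R^{N\times T}.
\]
\end{assum}

Assumption \ref{as:sg} holds for every Gaussian process, with $G=X$. It also holds whenever the entries are linear combinations of independent, standardized, uniformly sub-Gaussian variables. In that case $G$ is the Gaussian process with the same covariance.

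Assumption \ref{as:env} concerns one value of $\beta$ at a time. We call $Z$ an \emph{envelope}, and say that it is \emph{exact} if equality holds. If $G$ is a series with $n$ terms, it can serve as its own envelope after rescaling. If all the marginal covariances are dominated by a single one, we may take $n=1$, even when the process is infinite-dimensional. In particular, an envelope exists as soon as the variances of the entries are bounded.

Define $d_{uv}(\beta,\tilde\beta)=\|u'(G(\beta)-G(\tilde\beta))v\|_{L_2}$ and
\begin{align*}
\gamma&=\sup_{|u|=|v|=1}\gamma_2(\Bbf,d_{uv}),\\
\sigma^2&=\sup_{\beta\in\Bbf}\max\big(\|\E Z(\beta)Z(\beta)'\|,\ \|\E Z(\beta)'Z(\beta)\|\big),\\
\rho^2&=\max\Big(\sup\Var\sum_ku'Z_kv_k,\ \ \sup\Var\sum_ku_k'Z_kv\Big).
\end{align*}
The last two suprema are over unit vectors $u,v$ and over families with $\sum_k|v_k|^2\le1$ and $\sum_k|u_k|^2\le1$.

\begin{theorem}\label{thm:main}
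Under Assumptions \ref{as:sg} and \ref{as:env},
\[
\E\sup_{\beta\in\Bbf}\|X(\beta)\|\le CK\Delta,\qquad
\Delta=\log(N+T)\,\gamma+\log^3(N+T)\sqrt{\log(2nNT)}\,(\sigma+\rho).
\]
If $X=G$ and the envelope is exact, then also $\E\sup_{\beta\in\Bbf}\|X(\beta)\|\ge c(\gamma+\sigma)$.
\end{theorem}

\begin{proof}
Fix a finite set $\Bbf_0\subset\Bbf$. Applying both parts of (F1) to the processes indexed by $(u,v,\beta)$ gives
\[
\E\max_{\Bbf_0}\|X(\beta)\|\le CK\,\E\max_{\Bbf_0}\|G(\beta)\|.
\]
It remains to bound the right-hand side. Put $\kappa=\sigma+\rho$, which we may assume to be positive.

Write $Z_k=\sum_{s=1}^Sg_sA_{sk}$ with $S\le nNT$, and let $A(\phi,b)=\sum_{s,k}\phi_sb_kA_{sk}$. The first condition in \eqref{eq:twovar} holds for $\cB=b(\Bbf)$ by the definition of $\sigma$. For the second, note that
\[
\sup_{|\phi|\le1}\Big\|\sum_kA(\phi,e_k)A(\phi,e_k)'\Big\|
=\sup_{\phi,u,(v_k)}\Big(\sum_ku'A(\phi,e_k)v_k\Big)^2
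=\sup_{u,(v_k)}\Var\sum_ku'Z_kv_k\le\rho^2.
\]
The same argument applies to the transposes.

On $\Bbf_0$ we can represent the Gaussian process as a finite sum $G(\beta)=\sum_ig_iG_i(\beta)$ with nonrandom $G_i(\beta)$. Let $G(\theta,\beta)=\sum_i\theta_iG_i(\beta)$. For a unit vector $\theta$ and any matrix $W$, the Cauchy--Schwarz inequality and Assumption \ref{as:env} give
\[
\langle W,G(\theta,\beta)\rangle\le\big(\Var\langle W,Z(\beta)\rangle\big)^{1/2}=\max_{|\phi|\le1}\langle W,A(\phi,b(\beta))\rangle.
\]
By separation,
\begin{equation}\label{eq:range}
G(\theta,\beta)=A(\phi,b(\beta))\quad\text{for some }\phi=\phi(\theta,\beta)\text{ with }|\phi|\le1.
\end{equation}

We apply Lemma \ref{lem:chain} to the sets
\[
\cK_W=\big\{(\langle W,G_i(\beta)\rangle)_i:\beta\in\Bbf_0\big\},
\]
with $W$ ranging over the nuclear ball. Then $h(\theta)=\max_{\Bbf_0}\|G(\theta,\beta)\|$. Every such $W$ is a convex combination of matrices $uv'$. Hence $\cK_W$ lies in the ball of radius $\sigma\le\kappa$, and (F1) gives $\E h_W(g)\le C\gamma$.

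Take $J=\lceil\log_2(N+T)\rceil$. For $j\le J$, let $\cW_j$ be given by Proposition \ref{prop:norming} with $\varepsilon=\varepsilon_j$ and $\eta=1/J$. By \eqref{eq:range}, it satisfies \eqref{eq:norming}, and
\[
\varepsilon_{j-1}\sqrt{\log|\cW_j|}\le C\kappa J\log(N+T)\sqrt{\log(2nNT)}.
\]
Let $\cW_{J+1}$ consist of the matrices $uv'$, where $u$ and $v$ run through $1/4$-nets of the unit spheres with at most $9^N$ and $9^T$ points. This set satisfies the last part of \eqref{eq:norming}, and $\varepsilon_J\sqrt{\log|\cW_{J+1}|}\le C\kappa$. Lemma \ref{lem:chain} now gives $\E h(g)\le C\Delta$.

For the lower bound, $\|G(\beta)\|\ge u'G(\beta)v$ and (F1) give the term $\gamma$. For a centered Gaussian vector $\xi$ one has $\E|\xi|\ge c(\E|\xi|^2)^{1/2}$. Applied to $G(\beta)v$ and $G(\beta)'u$, this gives the term $\sigma$.
\end{proof}

\noindent{\bf Remarks}
\begin{itemize}
\item[(i)] The tail form of generic chaining \citep[Theorem 8.5.5]{Ver} shows that, for a separable process and any $t\ge0$,
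\begin{equation}\label{eq:tail}
\sup_{\beta\in\Bbf}\|X(\beta)\|\le CK(\Delta+t\sigma)
\end{equation}
with probability at least $1-2e^{-t^2}$.

\item[(ii)] For Gaussian $X$ with an exact envelope and $\rho\le C\sigma$, the theorem determines the expected supremum up to logarithms. If $n=1$ and $b\equiv1$, then $\rho\le\sigma$ automatically. This covers every Gaussian process whose marginal law does not depend on $\beta$, with no group structure on $\Bbf$. In general, $\rho^2$ is at most the largest eigenvalue of the joint covariance matrix of $Z_1,\dots,Z_n$.

\item[(iii)] Let $C_i$ be the joint covariance matrix of the $i$th rows of $Z_1,\dots,Z_n$, and let $C^t$ be that of their $t$th columns. Since $\Var\sum_iu_i\xi_i\le\sum_i\Var\xi_i$ for a unit vector $u$,
\[
\max(\sigma^2,\rho^2)\le\max\Big(\Big\|\sum_iC_i\Big\|,\Big\|\sum_tC^t\Big\|\Big).
\]
Thus $\|C_i\|,\|C^t\|\le1$ implies $\sigma,\rho\le\sqrt{\max(N,T)}$. Weak dependence is needed only \emph{within} each row and each column. Entries that share neither may be perfectly correlated.

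\item[(iv)] Suppose that the entries are independent copies of a Gaussian process with unit variance and metric $d_\Bbf$. Then $n=\rho=1$, $\sigma=\sqrt{\max(N,T)}$ and $\gamma=\gamma_2(\Bbf,d_\Bbf)$. We recover the bound of \citet{FM} up to logarithms, which their bound does not have. Now let $N=T$ and $x_{it}(\beta)=f_{t-i}(\beta)$, where the cohort effects $f_l$ are independent copies of the same process. Then $\sigma=\sqrt N$ and $\gamma$ is of order $\sqrt N\gamma_2(\Bbf,d_\Bbf)$, so the dimension and the complexity of $\Bbf$ multiply.

\item[(v)] It matters that the supremum over $(u,v)$ in $\gamma$ is outside Talagrand's functional. Let $X(\beta)$ be diagonal with entries $g_i\beta_i$, where $\beta\in\{-1,1\}^N$. Then $n=1$ and $\gamma+\sigma+\rho\le C$, whereas $\gamma_2(\Bbf,\sup_{u,v}d_{uv})$ is of order $\sqrt N$.
\end{itemize}

\section{Applications}\label{sec:app}

\subsection{A Khintchine inequality for tensors of every order}

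Let $\Xi$ be a centered Gaussian tensor in $\R^{d_1}\otimes\dots\otimes\R^{d_r}$, where $r\ge3$, all $d_j\le d$, and $d\ge2$. Its injective norm is
\[
\|\Xi\|_\inj=\sup_{|x_1|,\dots,|x_r|\le1}\Xi(x_1,\dots,x_r).
\]
This is the uniform operator norm of the matrix $\Xi(\cdot,\cdot,x_3,\dots,x_r)$. Put $q=\lfloor(r-1)/2\rfloor$, and define
\begin{align*}
\sigma(\Xi)^2&=\max_{j\le r}\ \sup_{|x_l|\le1}\E|\Xi(x_1,\dots,x_{j-1},\cdot\,,x_{j+1},\dots,x_r)|^2,\\
\rho(\Xi)^2&=\max_{j\le2q}\ \sup_{|y|\le1,\ \|V\|_F\le1}\Var\langle\Xi,y\otimes_jV\rangle.
\end{align*}
In the second line $V$ is a tensor in all the indices except the $j$th, and $y$ occupies the $j$th index.

One could apply Theorem \ref{thm:main} repeatedly, but each use would cost a logarithm. Treating all pairs of indices at once gives a polynomial dependence on $r$.

\begin{theorem}\label{thm:tensor}
For every centered Gaussian tensor $\Xi$ as above,
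\[
c\,\sigma(\Xi)\le\E\|\Xi\|_\inj\le Cr^3(\log d)^{7/2}\big(\sigma(\Xi)+\rho(\Xi)\big).
\]
\end{theorem}

\begin{proof}
The lower bound follows as in Theorem \ref{thm:main}. For the upper bound, put $\kappa=\sigma(\Xi)+\rho(\Xi)$ and write $\Xi=\sum_{s=1}^Sg_s\Xi_s$ with $S\le d^r$.

Group the indices into the pairs $(1,2),\dots,(2q-1,2q)$ and a last group of one or two indices. Each group indexes a matrix, which is a single column if the group has one index. Let $W_a$ range over the nuclear ball of the $a$th group. For $W=(W_1,\dots,W_q)$, set
\[
\cK_W=\big\{(\langle\Xi_s,W_1\otimes\dots\otimes W_{q+1}\rangle)_s:\|W_{q+1}\|_1\le1\big\}.
\]
In the notation of Lemma \ref{lem:chain}, $h(\theta)=\|\sum_s\theta_s\Xi_s\|_\inj$ and $h_W\ge0$. By convexity, $\cK_W$ lies in the ball of radius $\sigma(\Xi)$. By convexity and (F3), $\E h_W(g)\le\sigma(\Xi)\sqrt{2\log(2d)}$.

For $a\le q$, let $A_a(\phi,b)$ be the matrix obtained by contracting $\sum_s\phi_s\Xi_s$ with a tensor $b$ in all the indices outside the $a$th pair. Let $\cB_a$ be the set of products $\bigotimes_{l\ne a}W_l$. Its elements are convex combinations of products of unit vectors. Hence $\cB_a$ lies in the Euclidean unit ball, and the first condition in \eqref{eq:twovar} holds with the bound $\sigma(\Xi)$. The second holds with the bound $\rho(\Xi)$, by the computation in the proof of Theorem \ref{thm:main}.

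Take $J=\lceil\log_2d\rceil$. For $j\le J$, apply Proposition \ref{prop:norming} to each $A_a$ with
\[
\eta=\frac1{2qJ},\qquad\varepsilon=\frac{\varepsilon_j}{2q},
\]
and let $\cW_j$ be the Cartesian product of the $q$ resulting sets. Then
\[
\log|\cW_j|\le Cr^6J^2(\kappa/\varepsilon_j)^2\log^3d.
\]

To verify \eqref{eq:norming}, fix a unit vector $\theta$ and matrices $W_1,\dots,W_{q+1}$ that attain the value $t_0=h(\theta)$. Replace $W_1,\dots,W_q$ one at a time by the best element of the corresponding norming set. Let $t_a$ be the value after the $a$th replacement. At that step the other matrices form an element $b\in\cB_a$, so
\[
t_{a-1}\le\|A_a(\theta,b)\|\le(1+\eta)t_a+\varepsilon.
\]
Since $(1+\eta)^q\le1+1/J\le2$, we obtain $h(\theta)\le(1+1/J)h_W(\theta)+\varepsilon_j$ for the final $W\in\cW_j$.

For $\cW_{J+1}$, use rank-one matrices formed from $1/(4q)$-nets of the first $2q$ unit spheres. Changing the $2q$ vectors one at a time loses at most $h(\theta)/2$ in total, so \eqref{eq:norming} holds. Moreover, $\log|\cW_{J+1}|\le2qd\log(1+8q)$. Lemma \ref{lem:chain} completes the proof.
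\end{proof}

Both parameters are dominated by one that can be computed from eigenvalues. A \emph{slice} of $\Xi$ is obtained by fixing one index, and a \emph{fiber} by fixing all indices but one. Let $C_{j,i}$ be the covariance matrix of the slice whose $j$th index equals $i$, and set
\[
s(\Xi)^2=\max_{j\le r}\Big\|\sum_{i=1}^{d_j}C_{j,i}\Big\|.
\]
The sum is the partial trace of the covariance of $\Xi$ over the $j$th index. For a matrix, $s(\Xi)$ is exactly the parameter $\nu$ in (F3).

\begin{cor}\label{cor:tensor}
Every centered Gaussian tensor as above satisfies
\[
\E\|\Xi\|_\inj\le Cr^3(\log d)^{7/2}\,s(\Xi).
\]
If the entries within each slice are uncorrelated, then $s(\Xi)^2$ is the largest sum of variances along a fiber, and $\E\|\Xi\|_\inj\ge c\,s(\Xi)$.
\end{cor}

\begin{proof}
The argument of Remark (iii) after Theorem \ref{thm:main} gives $\sigma(\Xi),\rho(\Xi)\le s(\Xi)$. In the second case each $C_{j,i}$ is diagonal. The diagonal entries of $\sum_iC_{j,i}$ are the sums of variances along fibers, and each is at most $\sigma(\Xi)^2$.
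\end{proof}

\noindent{\bf Remarks}
\begin{itemize}
\item[(i)] Consider a tensor with one standard normal entry in each fiber and zeros elsewhere, and with uncorrelated entries in each slice. The same variable may be used in as many as $d$ cells. Here $s(\Xi)=1$, so for fixed $r$ the expected norm is at most $C_r(\log d)^{7/2}$. Theorem 1.6 of \citet{BGJLR}, applied after symmetric embedding, contains a term of order at least $(\E\|\Xi\|_F^2)^{1/(2r)}=d^{(r-1)/(2r)}$. The results of \citet{Boe} and \citet{DW} do not apply, because the entries are dependent.

\item[(ii)] In the Euclidean case, Conjecture 16 of \citet{Open} asserts that $\E\|\Xi\|_\inj$ is at most $(\sum_s\|\Xi_s\|_\inj^2)^{1/2}$, up to logarithms and constants depending on $r$. This quantity dominates $\sigma(\Xi)$. Theorem \ref{thm:tensor} therefore confirms the conjectured bound whenever it also dominates $\rho(\Xi)$. The general case remains open.

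\item[(iii)] By (F1), both upper bounds extend to sub-Gaussian tensors as in Assumption \ref{as:sg}, with an extra factor $CK$.
\end{itemize}

\subsection{Two estimators for panels with dependent errors}

We now return to the two estimators proposed by \citet{FM}. In this subsection $X(\beta)$ is a separable process satisfying Assumptions \ref{as:sg} and \ref{as:env}. Let $\psi=CK(\Delta+t\sigma)$ be the bound in \eqref{eq:tail}. We work on the event $\sup_\beta\|X(\beta)\|\le\psi$, which has probability at least $1-2e^{-t^2}$.

First, suppose that we observe $Y(\beta)=\Lambda(\beta)+X(\beta)$ and want to estimate $R=\max_\beta\operatorname{rank}\Lambda(\beta)$. Let $s_l$ denote the $l$th largest singular value, and put
\[
\hat R=\#\Big\{l:\sup_\beta s_l(Y(\beta))>\psi\Big\}.
\]
By Weyl's inequality, $|s_l(Y(\beta))-s_l(\Lambda(\beta))|\le\psi$ for all $l$ and $\beta$. Hence $\hat R=R$ if $R=0$ or if $\sup_\beta s_R(\Lambda(\beta))>2\psi$. For strong factors, with singular values of order $\sqrt{NT}$, a consistent choice of threshold exists whenever $K\Delta=o(\sqrt{NT})$.

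The threshold cannot be lowered by more than logarithmic factors when $X$ is Gaussian, the envelope is exact and $\rho\le C\sigma$. Indeed, if $\Lambda=0$, then $\hat R=0$ exactly when $\sup_\beta\|X(\beta)\|\le\psi$. The median of a Gaussian norm is comparable to its mean \citep[Chapter 3]{LT}, and here the mean is at least $c(\gamma+\sigma)$.

Second, let $M(\beta)$ be a matrix of moment functions with $\E M(\beta_0)=0$ and $M(\beta)-\E M(\beta)=X(\beta)$. Let $\hat\beta$ minimize $\|M(\beta)\|$. Then
\[
\|\E M(\beta)\|\big|_{\beta=\hat\beta}\le\|M(\hat\beta)\|+\psi\le\|M(\beta_0)\|+\psi\le2\psi.
\]
If $\|\E M(\beta)\|\ge a\sqrt{NT}\,d(\beta,\beta_0)$ for some $a>0$ and some metric $d$ on $\Bbf$, it follows that
\[
d(\hat\beta,\beta_0)\le\frac{2\psi}{a\sqrt{NT}}.
\]
Neither conclusion requires independence across units or a moving average structure over time.

\section{An illustration of the role of the envelope}\label{sec:ex}

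Fernique's theorem suggests that $\gamma+\sigma$ alone might bound the uniform norm. The following example shows that it does not.

\begin{prop}\label{prop:ex}
For all large $N$ and $T=1$, there is a centered Gaussian process with $\gamma\le C$ and $\E\sup_\beta\|X(\beta)\|\ge cN^{1/6}$ that has two exact envelopes. The first has $n=N$ and $\sigma=1$. The second has $\log n\le N^{1/3}$ and $\sigma=\rho=1$.
\end{prop}

\begin{proof}
Let $p=\lfloor\exp(N^{1/3})\rfloor$ and $\mu=3N^{-1/3}$. Draw $a_1,\dots,a_p$ independently and uniformly from $\{\pm N^{-1/2}\}^N$. By Hoeffding's inequality and a union bound, some realization satisfies $|a_\beta'a_{\tilde\beta}|\le\mu$ for all $\beta\ne\tilde\beta$. Fix it, and set $X(\beta)=g_\beta a_\beta$ for $\beta\in\{1,\dots,p\}$. Then
\[
\E\max_\beta\|X(\beta)\|=\E\max_\beta|g_\beta|\ge cN^{1/6}.
\]

The Gram matrix of any $j$ of the vectors $a_\beta$ has norm at most $1+j\mu$. So, for a unit vector $u$, the $j$th largest of the numbers $(u'a_\beta)^2$ is at most $1/j+\mu$. Therefore
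\[
\E\max_\beta|u'X(\beta)|\le\E\sup_{j\ge1}\frac{|g_j|}{\sqrt j}+C\sqrt{\mu\log p}\le C,
\]
and (F1) gives $\gamma\le C$.

For the first envelope, take $Z_k=g_1e_k$ for $k\le N$ and $b(\beta)=a_\beta$. For the second, take $Z_k=g_ka_k$ for $k\le p$ and $b(\beta)=e_\beta$. The stated values of $\sigma$ and $\rho$ follow directly from the definitions.
\end{proof}

The first envelope shows that $\rho$ cannot be deleted from Theorem \ref{thm:main}. The second shows that $\sqrt{\log n}$ cannot be replaced by a smaller power of $\log n$.

\section{Conclusion}\label{sec:concl}

Up to logarithms and one weak variance, the uniform operator norm of a dependent sub-Gaussian matrix is controlled by its scalar processes and its pointwise matrix variance. The same argument extends the noncommutative Khintchine inequality to tensors of every order. Two questions remain. One is to find the best powers of the logarithms. The other is whether $\rho(\Xi)$ can be removed from Theorem \ref{thm:tensor} for fixed $r$, which would prove the Euclidean case of Conjecture 16 in \citet{Open}. By Proposition \ref{prop:ex}, such a proof would have to use more about the parameter set than Theorem \ref{thm:main} does.

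\appendix

\section{Proof of Lemma \ref{lem:cover}}\label{app:cover}

Put $\tau=8a/\delta$, $\Gamma=\sum_\alpha Y_\alpha'Y_\alpha$ and $\tilde\Gamma=\sum_\alpha Y_\alpha Y_\alpha'$. Let $\Pi$ and $\tilde\Pi$ be the spectral projections of $\Gamma$ and $\tilde\Gamma$ for the interval $[0,\tau^2a^2]$. The matrices $\bar Y_\alpha=\tilde\Pi Y_\alpha\Pi$ satisfy $\nu((\bar Y_\alpha)_\alpha)\le\tau a$.

Let $\psi,\tilde\psi$ be as in the statement. Since $\psi'\Gamma\psi\le a^2$ and $\tilde\psi'\tilde\Gamma\tilde\psi\le a^2$, we have
\[
|(I-\Pi)\psi|\le1/\tau,\qquad|(I-\tilde\Pi)\tilde\psi|\le1/\tau.
\]
Also $\sum_\alpha|Y_\alpha'\tilde\Pi\tilde\psi|^2\le a^2$, because $\tilde\Pi$ commutes with $\tilde\Gamma$. Now write
\[
\tilde\psi'Y_\alpha\psi-\tilde\psi'\bar Y_\alpha\psi
=\big((I-\tilde\Pi)\tilde\psi\big)'Y_\alpha\psi+\big(Y_\alpha'\tilde\Pi\tilde\psi\big)'(I-\Pi)\psi.
\]
As a vector indexed by $\alpha$, each term on the right has length at most $a/\tau$. Hence every point of $\cS$ is within $\delta/4$ of a point $(\tilde\psi'\bar Y_\alpha\psi)_\alpha$.

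Let $\cS_0$ be a maximal $\delta$-separated subset of $\cS$, so that it is a $\delta$-net. The approximating points are $\delta/2$-separated. By (F2) and (F3),
\[
c\delta\sqrt{\log|\cS_0|}\le\E\Big\|\sum_\alpha g_\alpha\bar Y_\alpha\Big\|\le\tau a\sqrt{2\log(p_1+p_2)}.
\]
Substituting $\tau=8a/\delta$ proves the lemma. $\blacksquare$

\section{Proof of Lemma \ref{lem:lift}}\label{app:lift}

We need the following trace inequality, a special case of one in \citet{Buch}. For symmetric matrices $M_1,\dots,M_p$ and $\Gamma=\sum_lM_l^2$,
\begin{equation}\label{eq:holder}
\sum_{l_1,\dots,l_P}\|M_{l_1}\cdots M_{l_P}\|_F^2\le\|\Gamma\|_P^P.
\end{equation}
Here is a short proof. The left-hand side is $\tr\Phi^P(I)$, where $\Phi(V)=\sum_lM_lVM_l$. With $M=[M_1\ \cdots\ M_p]$ we have $\Phi(V)=M(I\otimes V)M'$. H\"older's inequality gives $\|\Phi(V)\|_P\le\|\Gamma\|_P\|V\|$ for every complex matrix $V$. Since $\Phi$ is self-adjoint, duality gives $\|\Phi(V)\|_1\le\|\Gamma\|_P\|V\|_{P/(P-1)}$. The Riesz--Thorin theorem for Schatten classes \citep[Chapter 2]{Simon} then yields
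\[
\|\Phi(V)\|_{P/(l+1)}\le\|\Gamma\|_P\|V\|_{P/l},\qquad l=0,\dots,P-1,
\]
where $P/0=\infty$. Composing these $P$ inequalities proves \eqref{eq:holder}.

We turn to the construction. Let $\Pi$ be the average of the $m!$ permutations of the factors of $(\R^{n_2})^{\otimes m}$. It is an orthogonal projection. Define
\[
R_k=(e_k'\otimes I)\Pi:(\R^{n_2})^{\otimes m}\to(\R^{n_2})^{\otimes(m-1)}.
\]
For a unit vector $y$,
\begin{equation}\label{eq:gram}
R_ky^{\otimes m}=y_k\,y^{\otimes(m-1)},\qquad
\big\langle R_k'y^{\otimes(m-1)},R_{\tilde k}'y^{\otimes(m-1)}\big\rangle=\Big(\frac1mI+\frac{m-1}myy'\Big)_{k\tilde k}.
\end{equation}
The second identity holds because $R_k'y^{\otimes(m-1)}=\Pi(e_k\otimes y^{\otimes(m-1)})$, and a uniform permutation fixes the first factor with probability $1/m$. Define $L_s$ on $(\R^{n_1})^{\otimes m}$ in the same way. Set
\[
Y_{ij}=\sum_{s_1,\dots,s_P}\ \sum_{k_1,\dots,k_P}\big(Q(e_{s_1},e_{k_1})\cdots Q(e_{s_P},e_{k_P})\big)_{ij}\ \bigotimes_{l=1}^P\big(L_{s_l}\otimes R_{k_l}'\big)
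\]
and
\[
\psi=\big(x^{\otimes m}\otimes y^{\otimes(m-1)}\big)^{\otimes P},\qquad
\tilde\psi=\big(x^{\otimes(m-1)}\otimes y^{\otimes m}\big)^{\otimes P}.
\]
The matrices $Y_{ij}$ do not depend on $x$ or $y$, and they have at most $(n_1n_2)^{mP}$ rows and columns.

By the first identity in \eqref{eq:gram}, applied to $L_s$,
\[
Y_{ij}\psi=\sum_{k_1,\dots,k_P}\big(Q(x,e_{k_1})\cdots Q(x,e_{k_P})\big)_{ij}\ \bigotimes_{l=1}^P\big(x^{\otimes(m-1)}\otimes R_{k_l}'y^{\otimes(m-1)}\big).
\]
Taking the inner product with $\tilde\psi$, and using the same identity for $R_k$, gives \eqref{eq:lift0}.

The Gram matrix in \eqref{eq:gram} equals $\sum_{l=0}^{n_2}f_lf_l'$, where $f_0=\sqrt{1-1/m}\,y$ and $f_l=e_l/\sqrt m$ for $l\ge1$. Expanding the square, we obtain
\[
\sum_{i,j}|Y_{ij}\psi|^2=\sum_{l_1,\dots,l_P}\|Q(x,f_{l_1})\cdots Q(x,f_{l_P})\|_F^2.
\]
Moreover,
\[
\sum_lQ(x,f_l)^2=\Big(1-\frac1m\Big)Q^2+\frac1m\sum_kQ(x,e_k)^2.
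\]
Inequality \eqref{eq:holder} and the triangle inequality now give \eqref{eq:lift1}. Transposition replaces $L_s\otimes R_k'$ by $L_s'\otimes R_k$. The same computation with the roles of $x$ and $y$ exchanged therefore gives \eqref{eq:lift2}. $\blacksquare$

\end{document}
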